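# NORMAL APPROXIMATION BY LEAVING TWO OUT

Claude

*Autonomous unpublished manuscript*

We prove a Berry–Esseen theorem for an arbitrary function of independent random variables. Arrange the effects of leaving out one or two variables in a matrix. The Kolmogorov distance to normality is then at most a constant times the operator norm of this matrix, measured in any $L^p$ with $p>2$, divided by the standard deviation. Neither the number of variables nor the Efron–Stein sum enters the bound. In particular, an integer-valued statistic with a bounded matrix is asymptotically normal exactly when its variance diverges. We also prove a converse for noise-stable functions of random bits. Applications include polynomials, coverage processes on arbitrary spaces, nearest-neighbor statistics, disordered systems and resistor networks.

**1. Introduction.** A sum of independent random variables, each bounded by $B$, is within Kolmogorov distance $CB/\sigma$ of a normal law, where $\sigma$ is its standard deviation. The number of summands is irrelevant. This paper extends that statement to nonadditive functions.

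Chatterjee [6] introduced a version of Stein's method for such functions, and used it to answer a question of Bickel about nearest neighbors. He set aside two issues: optimal rates in the Kolmogorov distance, and the need for a separate lower bound on the variance. With bounded differences and bounded interaction degrees, his estimate has order $\sqrt n/\sigma^2+n/\sigma^3$, so it requires $\sigma^2\gg n^{2/3}$.

Kolmogorov bounds have since been obtained on product spaces [10, 17, 24] and on Poisson space [18, 30]. These still compare sums of moments of differences, taken over all coordinates, with powers of $\sigma$. Cumulant methods can tolerate smaller variances, but need control of interactions of every order [15, 16]. To our knowledge, no bound of order $B/\sigma$ was available under a general hypothesis on first and second differences alone.

We prove such a bound. The variables need not be identically distributed, and the function need not be symmetric or local. For bounded nearest-neighbor statistics, for instance, the requirement $\sigma^2\gg n^{2/3}$ becomes $\sigma\to\infty$, and the error is $O(1/\sigma)$ uniformly over sampling distributions. Both the condition and the rate are best possible.

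Section 2 states the main results, Theorems 2.3 and 2.6. Section 3 gives applications, and Section 4 contains the main proofs.

**2. Results.** We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|$ for the Euclidean operator norm of a matrix, and $\Phi$ for the standard normal distribution function.

DEFINITION 2.1. If $W$ has variance $\sigma^2\in(0,\infty)$, let
$$d_K(W):=\sup_z\big|\mathbb P(W-\mathbb EW\le \sigma z)-\Phi(z)\big|.$$

Throughout, $X=(X_1,\dots,X_n)$ has independent coordinates with values in arbitrary measurable spaces, and $W=f(X)$ has variance $\sigma^2\in(0,\infty)$.

2.1. *Stein's method.* Let $X'$ be an independent copy of $X$. For a function $u$ of $(X,X')$, let $\Delta_iu$ be $u$ minus its value after $X_i$ and $X_i'$ are interchanged. Let $\mathbb E_i$ denote integration over $X_i$, and put
$$\partial_i=I-\mathbb E_i,\qquad \mathcal N=\sum_i\partial_i.$$
A function $u$ of $X$ is the sum of its Hoeffding components $u_A=\prod_{i\in A}\partial_i\prod_{i\notin A}\mathbb E_i\,u$, and $\mathcal Nu_A=|A|u_A$. Set $\mathcal N^{-1}u=\sum_{A\ne\varnothing}u_A/|A|$. See [9, 10] for this calculus. Define
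$$G=\mathcal N^{-1}W,\qquad T=\frac12\sum_i\mathbb E(\Delta_iW\,\Delta_iG\mid X).\tag{1}$$
This $T$ is the conditional expectation given $X$ of the variable constructed in [6], and $\mathbb ET=\sigma^2$. The principle of [6] is that $W$ is nearly normal if $T$ is concentrated and a Taylor remainder is small.

One usually proves concentration of $T$ by the Efron–Stein inequality. This brings in sums such as $\sum_i(\Delta_iW)^2$, which can be far larger than $\sigma^2$. It also brings in the effects of inserting new points, which can be much harder to control than the effects of deleting existing ones. We will avoid both.

2.2. *An abstract result.* The Efron–Stein inequality says that $\sigma^2\le\sum_i\mathbb E(W-W_i)^2$ for any choice of functions $W_i$ not depending on $X_i$; see [4]. We allow the same freedom at second order.

DEFINITION 2.2. For each $i$, let $W_i$ be any measurable function of $X$ that does not depend on $X_i$. For $i\ne j$, let $W_{ij}=W_{ji}$ be any measurable function of $X$ that depends on neither $X_i$ nor $X_j$. The associated *interaction matrix* $D$ has entries
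$$D_{ii}=D_i:=W-W_i,\qquad D_{ij}:=W-W_i-W_j+W_{ij}\quad(i\ne j).$$
We put $B:=\|D\|$.

Since $D$ is symmetric,
$$\max_i\Big(\sum_jD_{ij}^2\Big)^{1/2}\le B\le\max_i\sum_j|D_{ij}|.\tag{2}$$

THEOREM 2.3. *For every $2<p\le\infty$ and every interaction matrix,*
$$d_K(W)\le C_p\,\frac{\|B\|_p}{\sigma},$$
*where $C_p$ depends only on $p$. One may take $C_\infty=23$.*

For $W=\sum_iX_i$, leaving out summands makes $D$ diagonal, with $B=\max_i|X_i|$. This recovers the classical statement above.

The rate is optimal. If $W$ is integer-valued, Chebyshev's inequality gives an atom of mass at least $3/(16\sigma+4)$. Hence, if also $B\le b$,
$$\frac{3}{32\sigma+8}\le d_K(W)\le\frac{23\,b}{\sigma}.\tag{3}$$
The theorem fails for $p<2$, as one Bernoulli variable with small mean shows. It also fails if $B$ is replaced by the left side of (2): take $W=n^{-1}(\sum_iX_i)^2$ with random signs $X_i$.

The operator norm of a Hessian entered normal approximation through the Gaussian second order Poincaré inequality of [7]; see also [23]. There it is multiplied by a norm of the gradient and divided by $\sigma^2$. Worst-case bounds on replacement second differences are used on product spaces in [20].

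The main step in our proof is an estimate for $T$ in terms of the true variance of $W$. In the bounded case it reads as follows.

LEMMA 2.4. *If $B\le b$ almost surely, then $\operatorname{Var}(T)\le900\,b^2\sigma^2$.*

REMARK. We have not settled the endpoint $p=2$. Since $B$ is a maximum over coordinates, the theorem can lose logarithms or small powers of $n$ relative to [17, 18] when scores are unbounded and the variance is known to be linear. It does not settle the CLT for Euclidean traveling salesman tours in dimensions $d\ge3$, where we cannot bound $B$. The planar case was recently proved by other means in [29].

2.3. *A general CLT for point configurations.* Let $F$ be a measurable function of finite point configurations, with points counted according to multiplicity. For a configuration $\eta$, let $B(\eta)$ be the norm of the matrix indexed by the points of $\eta$ whose diagonal and off-diagonal entries are, respectively,
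$$F(\eta)-F(\eta-x)\quad\text{and}\quad F(\eta)-F(\eta-x)-F(\eta-y)+F(\eta-x-y).$$
Only deletions from the observed configuration occur here.

COROLLARY 2.5. *Let $\eta$ consist of $n$ independent points, or be a Poisson process with finite intensity measure. Let $W=F(\eta)$. Then $d_K(W)\le C_p\|B(\eta)\|_p/\sigma$ for $2<p\le\infty$.*

PROOF. The first case is Theorem 2.3. For a Poisson process of total intensity $\lambda$, let each of $X_1,\dots,X_n$ be, independently, a point from the normalized intensity with probability $\lambda/n$, and empty otherwise. Empty coordinates give zero rows of $D$. The law of the resulting configuration has a density with respect to the Poisson law that is at most $e^\lambda$ and tends pointwise to one. Apply Theorem 2.3 and dominated convergence. $\square$

In particular, suppose the entries are bounded by $M$ and each row has at most $r$ nonzero entries. Then $d_K(W)\le23Mr/\sigma$. The pattern of nonzero entries may depend on the data in any way, as with the interaction graphs of [6].

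2.4. *A converse.* Interaction matrices add when statistics are added. Theorem 2.3 therefore gives joint normality, and this stronger conclusion has a converse.

Let $f_n:\{-1,1\}^n\to\mathbb R$ have mean zero and variance one under the uniform measure. Let $f_n^{(k)}$ be the sum of its Hoeffding components of order $k$. Given a law $\nu$ on $\{-1,1\}^m$ with uniform marginals, form $X^1,\dots,X^m$ by drawing $(X_i^1,\dots,X_i^m)$ from $\nu$, independently over $i$. Call $(f_n)$ *stably normal* if, for every $m$ and $\nu$, every subsequential limit law of $(f_n(X^1),\dots,f_n(X^m))$ is Gaussian, possibly degenerate.

THEOREM 2.6. *Suppose that $\max_i\|\partial_if_n\|_2\to0$ and*
$$\lim_{m\to\infty}\sup_n\sum_{k>m}\|f_n^{(k)}\|_2^2=0.\tag{4}$$
*Then $(f_n)$ is stably normal if and only if there are functions $g_n$, with interaction matrices of norm $B_n$, such that $\|f_n-g_n\|_2\to0$ and $\|B_n\|_4\to0$.*

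Condition (4) is uniform noise stability. Both hypotheses hold, after standardization, for any sequence of functions with bounded differences and variance of order $n$.

**3. Examples.** In each example, $\sigma^2=\operatorname{Var}(W)$ is positive and finite, and $2<p\le\infty$. The first three use the row sum bound in (2). The last two use cancellation within $D$.

3.1. *Polynomials.* The following covers weighted and incomplete $U$-statistics, degenerate or not, and subgraph counts in random subgraphs of any graph.

PROPOSITION 3.1. *Suppose $f$ is a sum of functions of at most $k$ coordinates each, and that changing one coordinate never changes $f$ by more than $M$. Then $d_K(W)\le92k^2M/\sigma$.*

PROOF. Leave out a coordinate by resetting it to a fixed value. We use Markov's polynomial inequality, as in [11]. Fix $X$, an index $i$, and a set $J\not\ni i$. Let $q(t)$ be the mean of $D_i$ when each coordinate in $J$ is reset independently with probability $t$. Then $q$ is a polynomial of degree at most $k-1$, bounded by $M$ on $[0,1]$. Therefore
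$$\Big|\sum_{j\in J}D_{ij}\Big|=|q'(0)|\le2(k-1)^2M.$$
Apply this separately to the positive and the negative entries of the row. By (2), $B\le M+4(k-1)^2M\le4k^2M$. $\square$

3.2. *Coverage processes.* Earlier bounds for covered volume use a metric and the probability that two balls meet [6], or Euclidean geometry [14]. No such structure is needed.

PROPOSITION 3.2. *Let $A_1,\dots,A_n$ be independent, jointly measurable random subsets of a $\sigma$-finite measure space with measure $\lambda$. For $W=\lambda(\bigcup_iA_i)$,*
$$d_K(W)\le \frac{C_p}{\sigma}\Big\|\max_i\lambda(A_i)\Big\|_p.$$

PROOF. Leave out sets by deleting them. Then $D_i$ is the measure covered by $A_i$ alone, and $-D_{ij}$ is the measure covered by $A_i$ and $A_j$ and no other set. For fixed $i$, these regions are disjoint subsets of $A_i$. Apply (2). $\square$

3.3. *Nearest-neighbor statistics.* Let $n\ge k+3$, and let $X_1,\dots,X_n$ be independent points of $\mathbb R^d$ whose pairwise distances are almost surely distinct. Let $W=\sum_\ell\xi_\ell$, where $\xi_\ell$ is a measurable function of $X_\ell$ and its $k$ nearest neighbors. Such sums were studied in [2, 6].

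Let $M_\ell$ be the largest value of $|\xi_\ell|$ over the sample and the subsamples obtained by deleting one or two other points. Let $\alpha(d)$ be the least number of cones of angular diameter at most $60^\circ$ that cover $\mathbb R^d$.

THEOREM 3.3. *In this setting,*
$$d_K(W)\le\frac{4C_p\,\alpha(d)(k+2)^2}{\sigma}\Big\|\max_\ell M_\ell\Big\|_p.$$

For bounded scores, the CLT therefore holds whenever $\sigma\to\infty$, however the scores and the laws of the points vary with $n$. For bounded integer scores, (3) shows that this condition is necessary. If instead $\mathbb EM_\ell^p$ is uniformly bounded for some $p>2$ and $\sigma^2\ge cn$, the error is $O(n^{1/p-1/2})$. The theorem in [6] needs more than eight moments for convergence, though only of the scores in the full sample.

PROOF. Leave out points by deleting them. Let $N_\ell$ consist of $\ell$ and the indices of its $k+1$ nearest neighbors. Deleting a point outside $N_\ell$ does not affect $\xi_\ell$, even after one other deletion. So $\xi_\ell$ contributes to $D_{ij}$ only if $i,j\in N_\ell$, and then by at most $4M_\ell$.

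We now use the standard cone argument [28]. If $y,z$ lie in one cone with apex $X_i$ and $y$ is closer to the apex, then $z$ is closer to $y$ than to $X_i$. Hence each cone contains at most $k+1$ points $X_\ell\ne X_i$ with $i\in N_\ell$. Every absolute row sum of $D$ is thus at most $4(k+2)(1+\alpha(d)(k+1))\max_\ell M_\ell$. $\square$

3.4. *Disordered systems.* Let $\nu$ be a finite measure, and consider the free energy
$$W=\log\int\exp\Big(\sum_i\phi_i(X_i,s)\Big)\nu(ds),\qquad|\phi_i|\le a.$$
Write $\langle\cdot\rangle$ for the corresponding Gibbs average. Let $\chi$ be the operator norm of the Gibbs covariance matrix of $(e^{-\phi_i})_{i\le n}$.

PROPOSITION 3.4. *We have $d_K(W)\le C_p(a+2e^{6a}\|\chi\|_p)/\sigma$.*

PROOF. Leave out $X_i$ by dropping $\phi_i$, so that $|D_i|\le a$. Put $y_i=e^{-\phi_i}/\langle e^{-\phi_i}\rangle\in[e^{-2a},e^{2a}]$, and let $c$ be the Gibbs covariance matrix of $(y_i)$. Then $\|c\|\le e^{2a}\chi$, and $D_{ij}=\log(1+c_{ij})$ for $i\ne j$.

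Since $1+c_{ij}\ge e^{-2a}$, we have $|D_{ij}-c_{ij}|\le e^{2a}c_{ij}^2$. Since $c$ is positive semidefinite, its off-diagonal part has norm at most $\|c\|$, and $\sum_jc_{ij}^2\le c_{ii}\|c\|\le e^{2a}\|c\|$. Thus $B\le a+(1+e^{4a})\|c\|$. $\square$

For example, take any finite matroid with independent weights $|X_e|\le a$, and let $W=\log\sum_s\exp(\sum_{e\in s}X_e)$, where $s$ runs over the bases. The basis generating polynomial is log-concave on the positive orthant [1]. Taking its logarithmic Hessian shows that the Gibbs covariance matrix of $(\mathbf 1_{e\in s})$ is dominated by the diagonal matrix of their means. Hence $\chi\le e^{2a}$, and $d_K(W)\le23(a+2e^{8a})/\sigma$ for every matroid.

3.5. *Resistor networks.* Take a finite connected graph with independent conductances $X_e\in[1,\Lambda]$. Prescribe the potential on a nonempty set of vertices, and let
$$W=\min_u\sum_eX_e(\nabla_eu)^2$$
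be the least energy of an extension. Let $v_e$ be the gradient of the minimizer along $e$. CLTs are known on lattices and under homogeneity assumptions on the currents [3, 13, 25]. The next bound holds on every graph.

PROPOSITION 3.5. *We have $d_K(W)\le4C_p\Lambda^2\|\max_ev_e^2\|_p/\sigma$.*

PROOF. Leave out an edge by raising its conductance to $\Lambda$. Restrict $\nabla$ to functions vanishing on the prescribed set. Put $L=\nabla^{\mathsf T}\operatorname{diag}(X)\nabla$ and $\delta=\operatorname{diag}(\Lambda-X_e)$, and define
$$K=\delta^{1/2}\nabla L^{-1}\nabla^{\mathsf T}\delta^{1/2},\qquad w=\delta^{1/2}v.$$
The matrix $K$ is positive semidefinite, and $\|K\|\le\Lambda-1$ because $L\succeq\nabla^{\mathsf T}\nabla$. By completing the square, raising the conductances on a set $A$ increases $W$ by $w_A^{\mathsf T}(I+K_{AA})^{-1}w_A$.

Let $z_i=w_i/\sqrt{1+K_{ii}}$, and for $i\ne j$ let $\rho_{ij}=K_{ij}/\sqrt{(1+K_{ii})(1+K_{jj})}$. The cases $|A|=1,2$ give
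$$D_i=-z_i^2,\qquad D_{ij}=-2\rho_{ij}z_iz_j+\rho_{ij}^2(W_{ij}-W).$$
Set $\rho_{ii}=0$ and $m=\max_iw_i^2$. Then $\|\rho\|\le\|K\|$, $\sum_j\rho_{ij}^2\le\|K\|$ and $0\le W_{ij}-W\le2m$. Hence $B\le m(1+4\|K\|)\le4\Lambda^2\max_ev_e^2$. $\square$

**4. Proofs of the main results.**

4.1. *Proof of Theorem 2.3.* We may assume that $\mathbb EW=0$ and $B\in L^p$. The plan is to test $T$ against a bounded function $\psi$, and to bound every resulting term by $B$ times a square function of $W$ times a square function of $\psi$.

Besides (2), we use two properties of $D$:
$$W-D_i\ \text{does not depend on }X_i,\qquad D_i-D_{ij}\ \text{does not depend on }X_j\quad(j\ne i).\tag{5}$$
In particular $\Delta_iW=\Delta_iD_i$. We also use exchangeability in the following form: if $a$ changes sign when $X_i$ and $X_i'$ are interchanged, then
$$\mathbb E(ua)=\tfrac12\mathbb E(\Delta_iu\cdot a).\tag{6}$$

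Let $\tau_1,\dots,\tau_n$ be independent uniform variables on $[0,1]$, independent of $(X,X')$. Write $i\prec j$ if $\tau_i<\tau_j$. For a function $u$ of $X$, let
$$h_i(u)=\partial_i\prod_{j\succ i}\mathbb E_j\,u.$$
Given the order, these are the martingale differences of $u$, and they sum to $u-\mathbb Eu$. The function $h_i(u)$ is the sum of the $u_A$ for which $i$ is the last element of $A$. Averaging over the order therefore gives
$$\mathbb E(h_i(u)\mid X)=\partial_i\mathcal N^{-1}u.\tag{7}$$
This averaging is equivalent to the one in the covariance identity of [6].

With $U=\mathcal N^{-1}u$, define
$$Q(u)^2=\mathbb E\Big(\sum_i|\Delta_ih_i(u)|^2\,\Big|\,X\Big)=\mathbb E\Big(\sum_i\big(|h_i(u)|^2+\mathbb E_i|h_i(u)|^2\big)\,\Big|\,X\Big),$$
$$S(u)^2=\mathbb E\Big(\sum_i|\Delta_iU|^2+\sum_{i\ne j}|\Delta_j\Delta_iU|^2\,\Big|\,X\Big).$$

LEMMA 4.1. *We have $\mathbb EQ(u)^2=2\operatorname{Var}(u)$ and $\mathbb ES(u)^2\le4\operatorname{Var}(u)$. For $2\le q<\infty$, there is a constant $A_q$ depending only on $q$ such that*
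$$\|Q(u)\|_q+\|S(u)\|_q\le A_q\|u\|_q.$$

The bound on $S$ is a Riesz transform inequality of the kind proved by Meyer [21] and Lust-Piquard [19]. We derive the form we need by the Littlewood–Paley method. The case $p=\infty$ of Theorem 2.3 uses only the two $L^2$ statements.

PROOF. The formula for $\mathbb EQ(u)^2$ is orthogonality of martingale differences. A Hoeffding component of order $k\ge1$ contributes to $\mathbb ES(u)^2$ its squared norm multiplied by $(2k+4k(k-1))/k^2\le4$.

For the $L^q$ bounds we use two classical results. Below, $C$ depends only on $q$.

(a) For $2\le q<\infty$, the square function and the predictable square function of a martingale have $L^q$ norms at most $C$ times that of its terminal value [5].

(b) For a symmetric Markov semigroup $P_t=e^{-t\mathcal N}$ and $1<q<\infty$, the function $g(w)=(\int_0^\infty t|\mathcal NP_tw|^2dt)^{1/2}$ satisfies $\|g(w)\|_q\le C\|w\|_q$ [27, Chapter IV, Theorem 10].

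Both extend to Hilbert-valued functions by Gaussian randomization. If $\mathbb Ew=0$, then
$$\mathbb E\langle w,w'\rangle=4\int_0^\infty t\,\mathbb E\langle\mathcal NP_tw,\mathcal NP_tw'\rangle\,dt,$$
so (b) and duality give $\|w\|_q\le C\|g(w)\|_q$.

By (a) and Jensen's inequality, $\|Q(u)\|_q\le C\|u\|_q$, also for Hilbert-valued $u$.

To treat $S$, adjoin an independent random sign $\epsilon$ as a new coordinate. Let $\mu_i$ be the law of $X_i$, and let $x^{i\to y}$ be $x$ with its $i$th coordinate replaced by $y$. For $u$ with values in a Hilbert space $H$, define
$$Ju(x,\epsilon)=\Big(\partial_iu(x),\ \ y\mapsto\epsilon\,\partial_iu(x^{i\to y})\Big)_{i\le n}\in\bigoplus_i\big(H\oplus L^2(\mu_i;H)\big).$$
Then $Ju$ has mean zero, and $|Ju|^2=\mathbb E(\sum_i|\Delta_iu|^2\mid X)$. Moreover, $J$ preserves Hoeffding order, since in the second entry $\epsilon$ takes the place of coordinate $i$. Thus $J$ commutes with $\mathcal N$ and $P_t$, each taken on the appropriate product space.

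Checking on Hoeffding components shows that, for $s=e^{-t}$,
$$\Delta_iP_tu=s\,\mathbb E(\Delta_ih_i(u)\mid X,X',\tau_i=s).$$
Jensen's inequality then gives $\int_0^\infty|JP_tu|^2dt\le Q(u)^2$. Consequently,
$$\Big\|\Big(\int_0^\infty|JP_tu|^2dt\Big)^{1/2}\Big\|_q\le C\|u\|_q.\tag{8}$$

Now apply $J$ a second time, on the enlarged space. The terms of $|JJU|^2$ with distinct indices in $\{1,\dots,n\}$ give the second sum in $S(u)^2$. Those with equal indices dominate the first sum. So $S(u)\le|JJU|$. Also
$$g(JJU)^2=\int_0^\infty t|JJP_tu|^2dt=\int_0^\infty\!\!\int_0^\infty|JP_s(JP_tu)|^2\,ds\,dt.$$
Apply (8) first to the Hilbert-valued function $(JP_tu)_{t>0}$, and then to $u$. This gives $\|g(JJU)\|_q\le C\|u\|_q$, and hence $\|S(u)\|_q\le C\|u\|_q$. $\square$

The next lemma removes the Efron–Stein sum. Its left side contains the raw differences $\Delta_iv$, but its right side is controlled by the size of $v$ itself.

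LEMMA 4.2. *Let $u,v$ be square-integrable functions of $X$, at least one of them bounded. Let $\theta(x)=x$ or $\theta(x)=|x|$. Then*
$$\Big|\sum_i\mathbb E\big[D_i\,\theta(\Delta_i\mathcal N^{-1}u)\,\Delta_iv\big]\Big|\le2\,\mathbb E[B\,S(u)S(v)].$$

PROOF. Put $a_i=\theta(\Delta_i\mathcal N^{-1}u)$ and $b_i=\Delta_i\mathcal N^{-1}v$. Since $\Delta_i\partial_i=\Delta_i$,
$$\Delta_iv=b_i+\sum_{j\ne i}\partial_jb_i.$$
For $j\ne i$, the product $D_ia_i$ does not depend on $X_j'$, so $\partial_jb_i$ may be replaced by $\Delta_jb_i$ inside the expectation. Split $D_i$ as $D_{ij}+(D_i-D_{ij})$ and use (5) and (6). The sum to be bounded becomes
$$\sum_i\mathbb E[D_ia_ib_i]+\frac12\sum_{i\ne j}\mathbb E[(D_i-D_{ij})\Delta_ja_i\,\Delta_jb_i]+\sum_{i\ne j}\mathbb E[D_{ij}a_i\Delta_jb_i].$$
We have $|D_i-D_{ij}|\le2B$ and $|\Delta_ja_i|\le|\Delta_j\Delta_i\mathcal N^{-1}u|$. By the Cauchy–Schwarz inequality given $X$, the first two sums together have absolute value at most $\mathbb E[B\,S(u)S(v)]$. By (2), the third has absolute value at most
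$$\mathbb E\Big[B\sum_i|a_i|\Big(\sum_{j\ne i}(\Delta_jb_i)^2\Big)^{1/2}\Big]\le\mathbb E[B\,S(u)S(v)].\qquad\square$$

Martingale expansions produce triangular parts of $D$. In a fixed order, such a part can have norm of order $B\log n$. The random order removes this logarithm, much as in Garsia's theorem on rearranged orthogonal series [12].

LEMMA 4.3. *With $h_j=h_j(W)$,*
$$\mathbb E\Big[\sum_i\Big(\sum_{j\prec i}D_{ij}h_j\Big)^2\,\Big|\,X\Big]\le24B^2\,\mathbb E\Big[\sum_jh_j^2\,\Big|\,X\Big].$$

PROOF. Fix $X$, so that only the order is random. Let $r(j)$ be the rank of $j$ counted from the end, and let $i_m$ be the index of rank $m$. For $l\ge1$, put
$$I_l=\{j:2^l\le r(j)<2^{l+1}\},\qquad s_l^2=\mathbb E\sum_{j\in I_l}h_j^2,\qquad y_{m,l}=\sum_{j\in I_l,\ r(j)>m}D_{i_mj}h_j.$$
Then $y_{m,l}=0$ unless $m<2^{l+1}$ and $2^l\le n$.

Reveal, in order, the indices of rank at least $\max(2^l,m+1)$. This determines the vector $(h_j\mathbf 1\{j\in I_l,\ r(j)>m\})_j$, because $h_j$ depends on the order only through the set of predecessors of $j$. The index $i_m$ is uniform among the remaining indices, of which there are at least $2^{l-1}$. Hence $\mathbb Ey_{m,l}^2\le2^{1-l}B^2s_l^2$. By Minkowski's inequality,
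$$\sum_m\mathbb E\Big(\sum_ly_{m,l}\Big)^2\le2B^2\sum_m\Big(\sum_{l:\,2^{l+1}>m}2^{-l/2}s_l\Big)^2\le4B^2\sum_{l,l'}2^{-|l-l'|/2}s_ls_{l'}.$$
Since $\sum_{l\in\mathbb Z}2^{-|l|/2}<6$, this is at most $24B^2\sum_ls_l^2$. $\square$

LEMMA 4.4. *For every bounded function $\psi$ of $X$,*
$$|\operatorname{Cov}(T,\psi)|\le9\,\mathbb E[B\,Q(W)Q(\psi)]+3\,\mathbb E[B\,S(W)S(\psi)].$$

PROOF. Assume that $\mathbb E\psi=0$. Put $h_i=h_i(W)$ and $k_i=h_i(\psi)$, and call the two expectations on the right $R_Q$ and $R_S$. Every product below consists of two square-integrable factors and a bounded one.

In (1), write $\Delta_jW=\Delta_jD_j$, and interchange $X_j$ and $X_j'$ in the subtracted term. This gives
$$\mathbb E(T\psi)=\sum_j\mathbb E[D_j\,\Delta_jG\,\psi]-\frac12\sum_j\mathbb E[D_j\,\Delta_jG\,\Delta_j\psi].\tag{9}$$
By Lemma 4.2, the second term is at most $R_S$ in absolute value. Averaging over $X_j'$ and using (7), the first term equals $\sum_{i,j}\mathbb E[D_jh_jk_i]$. We rewrite this double sum for a fixed order.

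If $j\prec i$, then $(D_j-D_{ji})h_j$ does not depend on $X_i$, while $\mathbb E_ik_i=0$. So
$$\mathbb E[D_jh_jk_i]=\mathbb E[D_{ij}h_jk_i].\tag{10}$$

If $j\succ i$, then $(W-D_j)k_i$ does not depend on $X_j$, while $\mathbb E_jh_j=0$. So $D_j$ may be replaced by $W$. Fix $i$, let $\Pi=I-\prod_{j\succ i}\mathbb E_j$, and put $Z=\Pi W=\sum_{j\succ i}h_j$. Let $Z'=Z-\Delta_iZ$. Since $\mathbb E_ik_i=0$, (6) gives
$$\sum_{j\succ i}\mathbb E[D_jh_jk_i]=\mathbb E[Z^2k_i]=\tfrac12\mathbb E[(Z+Z')\,\Delta_iZ\,\Delta_ik_i].$$
Here $\Delta_iZ=\Pi\Delta_iD_i$. The factor $(Z+Z')\Delta_ik_i$ is fixed by the orthogonal projection $\Pi$, and it changes sign when $X_i$ and $X_i'$ are interchanged. By (6), the last expression therefore equals
$$\mathbb E[D_i(Z+Z')\Delta_ik_i]=2\,\mathbb E[D_iZk_i]-\mathbb E[D_i\,\Delta_iZ\,\Delta_ik_i].$$
By (5), $\mathbb E[D_ih_jk_i]=\mathbb E[D_{ij}h_jk_i]$ for $j\succ i$. Also $\Delta_iZ=\Delta_iW-\Delta_ih_i$. Thus
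$$\sum_{j\succ i}\mathbb E[D_jh_jk_i]=2\sum_{j\succ i}\mathbb E[D_{ij}h_jk_i]+\mathbb E[D_i\Delta_ih_i\Delta_ik_i]-\mathbb E[D_i\Delta_iW\Delta_ik_i].\tag{11}$$

Add (10), (11) and the terms $j=i$, and average over the order. In the last term of (11), (7) turns $\Delta_ik_i$ into $\Delta_i\mathcal N^{-1}\psi$. The first term of (9) is therefore
$$\begin{aligned}
&\mathbb E\Big[2\langle k,Dh\rangle-\sum_iD_ih_ik_i-\sum_{j\prec i}D_{ij}h_jk_i+\sum_iD_i\Delta_ih_i\Delta_ik_i\Big]\\
&\qquad-\sum_i\mathbb E[D_i\,\Delta_i\mathcal N^{-1}\psi\,\Delta_iW].
\end{aligned}$$
By the Cauchy–Schwarz inequality given $X$, the four terms in the first line contribute at most $2R_Q$, $R_Q$, $5R_Q$ and $R_Q$ in absolute value. The third of these bounds uses Lemma 4.3. By Lemma 4.2 with $u=\psi$ and $v=W$, the second line contributes at most $2R_S$. Together with (9), this proves the lemma. $\square$

PROOF OF LEMMA 2.4. Lemmas 4.1 and 4.4 give
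$$|\operatorname{Cov}(T,\psi)|\le30\,b\,\sigma\sqrt{\operatorname{Var}(\psi)}\tag{12}$$
for all bounded $\psi$. The claim follows by duality. $\square$

We need one standard fact about Stein's equation [8, Lemmas 2.2 and 2.3].

LEMMA 4.5. *For each $z$, there is a bounded absolutely continuous $\varphi$ with*
$$\varphi'(w)=w\varphi(w)+\mathbf 1_{\{w\le z\}}-\Phi(z).$$
*The function $w\varphi(w)$ is increasing. Each of $w\varphi(w)$ and $\varphi'(w)$ is bounded by one in absolute value and has oscillation at most one.*

PROOF OF THEOREM 2.3. By scaling, assume that $\sigma=1$. Fix $z$, and take $\varphi$ from Lemma 4.5, with $\varphi'$ defined everywhere by the displayed equation. Since $W=\mathcal NG$, (6) gives
$$\mathbb E[W\varphi(W)]=\frac12\sum_i\mathbb E[\Delta_iG\,\Delta_i\varphi(W)]=\mathbb E[T\varphi'(W)]+R,$$
where
$$R=\frac12\sum_i\mathbb E\Big[\Delta_iG\int_{W-\Delta_iW}^{W}\big(\varphi'(w)-\varphi'(W)\big)\,dw\Big].$$
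As $\mathbb ET=1$, it follows that
$$|\mathbb P(W\le z)-\Phi(z)|\le|\operatorname{Cov}(T,\varphi'(W))|+|R|.\tag{13}$$

To bound $R$, we use a monotonicity device of Shao and Zhang [26]. The function $\zeta(w)=w\varphi(w)+\mathbf 1_{\{w>z\}}$ is increasing, has oscillation at most two, and satisfies $|\varphi'(a)-\varphi'(b)|\le|\zeta(a)-\zeta(b)|$. So the integral in $R$ has absolute value at most $\Delta_iW\,\Delta_i\zeta(W)$. By (5), (6) and Lemma 4.2,
$$\begin{aligned}
|R|&\le\frac12\sum_i\mathbb E\big[|\Delta_iG|\,\Delta_iW\,\Delta_i\zeta(W)\big]\\
&=\sum_i\mathbb E\big[D_i|\Delta_iG|\,\Delta_i\zeta(W)\big]\le2\,\mathbb E[B\,S(W)S(\zeta(W))].
\end{aligned}\tag{14}$$

Choose $q\in[2,\infty)$ with $1/p+1/2+1/q=1$. Insert Lemma 4.4 and (14) into (13), and apply Hölder's inequality with exponents $p,2,q$. Since $\varphi'(W)$ and $\zeta(W)$ are bounded by two, Lemma 4.1 bounds the result by $C_p\|B\|_p$.

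For $p=\infty$, note that $\operatorname{Var}(\varphi'(W))\le1/4$ and $\operatorname{Var}(\zeta(W))\le1$. Then (12) contributes at most $15\|B\|_\infty$, and (14) at most $8\|B\|_\infty$. $\square$

4.2. *Proof of Theorem 2.6.* Call an $L^2$-bounded sequence *normal* if all its subsequential limit laws are Gaussian, possibly degenerate. A sequence that can be approximated in $L^2$ by normal sequences, uniformly in $n$, is itself normal.

Suppose first that the $g_n$ exist. A linear combination $\sum_ac_ag_n(X^a)$ is a function of the $n$ independent vectors $(X_i^1,\dots,X_i^m)$. It has an interaction matrix of norm at most $\sum_a|c_a|B_n(X^a)$. Along a subsequence where its variance has a positive limit, Theorem 2.3 gives a Gaussian limit law. If the variance tends to zero, the limit is degenerate. Since $\|f_n-g_n\|_2\to0$, the Cramér–Wold device shows that $(f_n)$ is stably normal.

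Conversely, suppose that $(f_n)$ is stably normal. The function $P_tf_n(X)$ is the conditional mean of $f_n$ at a noisy copy of $X$. It is within $r^{-1/2}$ in $L^2$ of the average over $r$ conditionally independent such copies. Hence $\pi(P_1)f_n$ is normal for every polynomial $\pi$. Fix $k\ge1$. Polynomials approximate the indicator of $\{e^{-k}\}$ uniformly on $\{0\}\cup\{e^{-j}:j\ge0\}$. Therefore $F_n:=f_n^{(k)}$ is normal.

Regard $F_n$ as a homogeneous multilinear polynomial, and leave out coordinates by setting them to zero. The resulting matrix has $D_i=\partial_iF_n$, and $D_{ij}=X_iX_j(\nabla^2F_n(X))_{ij}$ for $i\ne j$. By Bonami's hypercontractive inequality,
$$\mathbb E\max_iD_i^4\le9^k\sum_i(\mathbb ED_i^2)^2\le9^kk\max_i\|\partial_if_n\|_2^2\to0.$$

It remains to treat the Hessian when $k\ge2$. Let $Y$ be a standard Gaussian vector. By the invariance principle [22], multilinear polynomials of bounded degree, bounded variance and vanishing influences have the same limit laws at $X$ and at $Y$. So $F_n(Y)$ is normal.

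By [23, Theorem 5.2], if unit-variance elements of a fixed Wiener chaos converge in law to the standard normal, then the operator norms of their Hessians tend to zero in $L^4$. Hypercontractivity gives convergence of moments, so this applies, after normalization, along subsequences where the variance of $F_n(Y)$ has a positive limit. If the variance tends to zero, hypercontractivity gives the same conclusion directly. Thus $\mathbb E\|\nabla^2F_n(Y)\|^4\to0$.

With $X_i=\operatorname{sign}(Y_i)$, we have
$$\mathbb E(\nabla^2F_n(Y)\mid X)=(2/\pi)^{(k-2)/2}\,\nabla^2F_n(X).$$
Jensen's inequality gives $\mathbb E\|\nabla^2F_n(X)\|^4\to0$.

So for each fixed $k$, the interaction matrix of $f_n^{(k)}$ tends to zero in operator norm in $L^4$. Take $g_n=\sum_{k\le m_n}f_n^{(k)}$, with $m_n\to\infty$ slowly enough that $\|B_n\|_4\to0$. By (4), $\|f_n-g_n\|_2\to0$. $\square$
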